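# Chasing Lines and Flats with $k$ Servers

Claude

*Autonomous unpublished manuscript*

## Abstract

In the *$k$-chasing of lines* problem, lines in $\mathbb R^d$ arrive one at a time, and one of $k$ servers must move onto each line before the next is revealed. The cost is the total distance travelled. This is the $k$-server problem with lines in place of points. Competitive algorithms are known for one server, but none exists for two servers in the plane if the requests are general convex sets.

We give the first competitive algorithm for $k$-chasing of lines, and of flats (affine subspaces) of every dimension. It is deterministic, and its ratio depends only on $k$ and $d$. More generally, a single server can chase arbitrary *unions of $k$ flats*. The proof constructs an online centroid set: each request is replaced by a bounded number of its points, and the optimum grows by a bounded factor.

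For unions of $k$ flats of dimension $j$ in Euclidean space, the ratio does not depend on the ambient dimension. The result extends to online $k$-median of flats and to mixed linear regression with movement costs. It also yields a dichotomy: in a family of closed convex sets that is invariant under translations and signed scalings, unions of two members can be chased deterministically if and only if every member is a flat.

# 1 Introduction

## 1.1 Background

In a chasing problem, sets $R_1,R_2,\ldots$ are revealed one by one. After seeing $R_t$, the algorithm picks $x_t\in R_t$ and pays $\|x_t-x_{t-1}\|$. It is *competitive* if its cost is within a fixed factor of the cheapest solution in hindsight.

Two classical examples are line chasing [12], with one server and requests that are lines, and the $k$-server problem [9, 14], with $k$ servers and requests that are points. We study their common generalization, with $k$ servers and requests that are flats. A placement of the servers is a point of $\mathbb R^{kd}$, and the placements that serve a request form a union of $k$ flats, one per server. We therefore work with one server that chases unions of flats.

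**Motivation.** An incomplete observation often confines an object to a flat. A camera gives a line, and a linear measurement gives a hyperplane. Marom and Feldman [16] use such examples to motivate clustering of lines around $k$ fixed centers. If the objects move and the observations are unlabelled, then maintaining $k$ positions that explain each new observation, with little movement, is $k$-chasing of flats.

## 1.2 Related Work

For one server, Friedman and Linial [12] gave a competitive algorithm for lines, and Bienkowski et al. [4] reduced the ratio to $3$. Antoniadis et al. [1] handled flats by induction on the dimension. All convex sets can be chased [5], with ratio $O(d)$ [3, 17].

Unions are harder. Unions of $k$ points can be chased [7, 13], with ratio $O(2^k)$ [10]. The CNN problem of Koutsoupias and Taylor [15] requests the union of a horizontal and a vertical line. It was solved by Sitters and Stougie [19]; see also [18]. That problem and its generalization to $k$ servers concern fixed coordinate directions. Our flats have arbitrary directions and may meet at arbitrarily small angles.

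The closest work is by Bubeck, Rabani and Sellke [6], who introduced convex chasing with several servers. They showed that no competitive algorithm exists for two servers and convex sets in the plane, or for one server and unions of two intervals. They gave competitive algorithms for a class of cost functions that covers online $k$-median of points; see also [8]. Lines and flats lie between their positive and negative results. We know of no earlier bound even for two servers and lines in the plane.

| Servers | Request | Competitive ratio | Paper |
|---|---|---|---|
| $1$ | line | $3$ | [4] |
| $1$ | convex set | $O(d)$ | [3, 17] |
| $1$ | union of $k$ points | $O(2^k)$ | [10] |
| $1$ | horizontal line $\cup$ vertical line | $O(1)$ | [18, 19] |
| $1$ | union of two intervals | unbounded | [6] |
| $k$ | point | $k$ | [9] |
| $2$ | convex set in $\mathbb R^2$ | unbounded | [6] |
| $1$ | union of $k$ Euclidean $j$-flats | function of $k,j$ | **here** |
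| $k$ | flat in $\mathbb R^d$ | function of $k,d$ | **here** |

*Table 1: Deterministic chasing results.*

## 1.3 Main Contribution

Our main technical result is an online algorithm that replaces a union of $k$ flats of dimension $j$ by at most $kd^j$ of its points, while preserving the optimum up to a bounded factor (Theorem 5). It implies:

1. A competitive algorithm for unions of $k$ flats (Theorem 6).
2. Competitive algorithms for $k$ servers chasing flats, online $k$-median of flats, and mixed linear regression (Corollary 7).
3. A characterization of flats as the only convex shapes whose unions can be chased deterministically (Theorem 8).

The plan comes from Marom and Feldman [16]. Their centroid set is obtained by *sliding* each optimal center along a line until it reaches a point determined by the input, at a constant-factor loss. Their coreset is organized around a rough solution that is computed first.

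We apply both ideas to moving solutions. We first compute a rough path, the *anchor*, which need not serve the requests. We then slide a solution inside the requested flat until one of its coordinates agrees with the anchor. This lowers the dimension by one, and we repeat.

The new difficulty is to choose a sliding direction that changes slowly while the requests change arbitrarily. We slide along the line joining two cheap solutions. Such a pair is useful only at times when both lie in the same flat, so no single pair suffices. We combine the pairs by a Helly-type theorem for paths (Theorem 15). Its special case of stationary paths is in the spirit of the Helly theorem for hypersurfaces of Deza and Frankl [11].

# 2 Problem Statement

## 2.1 Preliminaries

Write $[n]=\{1,\ldots,n\}$, and let $x(e)$ be the $e$th coordinate of $x\in\mathbb R^d$. Unless stated otherwise, $\|\cdot\|$ is the **maximum norm**, and $B(a,r)$ is its closed ball. Let $\mathrm{tow}_0(x)=x$ and $\mathrm{tow}_{h+1}(x)=2^{\mathrm{tow}_h(x)}$.

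**Definition 1 (instance).** An *instance* is a sequence $R=(R_0,\ldots,R_T)$ of nonempty closed subsets of $\mathbb R^d$, where $R_0=\{o\}$ is the starting point. It is a *$(k,j)$-instance* if each $R_t$ is given as a union of at most $k$ flats of dimension at most $j$.

**Definition 2 (path).** A *path* is a sequence $x=(x_0,\ldots,x_T)$ of points. Its length is $\mathrm{len}(x)=\sum_{t=1}^T\|x_t-x_{t-1}\|$. It *serves time $t$* if $x_t\in R_t$, and it *serves $R$* if it serves all times $0,\ldots,T$. The least length of a path that serves $R$ is $\mathrm{opt}(R)$.

**Definition 3 (work function).** For $p\in\mathbb R^d$, let $w_t(p)$ be the minimum of
$$\sum_{i=1}^t\|x_i-x_{i-1}\|+\|p-x_t\|$$
over $x_0\in R_0,\ldots,x_t\in R_t$.

The minimum is attained because the sets are closed and $R_0$ is a point. By the triangle inequality, $w_t$ is $1$-Lipschitz and $w_t(p)\ge w_{t-1}(p)\ge\|p-o\|$. Taking the last point of an optimal sequence shows that
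$$\text{for every }p\text{ there is }z\in R_t\text{ with }\ w_t(p)=w_t(z)+\|p-z\|.\tag{1}$$

**Definition 4 (cut).** Let $F$ be a flat and $a$ a point. If $F$ is a point, let $\mathrm{cut}(F,a)=F$. Otherwise let $\mathrm{cut}(F,a)$ be the union of the flats
$$\{x\in F\mid x(e)=a(e)\}$$
over all coordinates $e$ that are not constant on $F$. For a $(k,j)$-instance $R$ and a path $a$, the instance $\mathrm{cut}(R,a)$ replaces each flat $F$ of $R_t$ by $\mathrm{cut}(F,a_t)$.

For $j\ge1$, this is a $(kd,j-1)$-instance whose requests are subsets of the original ones. Note that $a\in F$ implies $a\in\mathrm{cut}(F,a)$.

## 2.2 Problem Statement and Theoretical Result

An algorithm is *online* if its output at time $t$ depends only on $R_0,\ldots,R_t$. It is *$\rho$-competitive* if it outputs a path that serves $R$ and has length at most $\rho\cdot\mathrm{opt}(R)$. All our algorithms are deterministic. We make no claim about their running time.

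**Theorem 5 (online centroid set).** Let $k,d\ge1$ and $0\le j\le d$. Given a $(k,j)$-instance $R$, Algorithm 3 computes online a $(kd^j,0)$-instance $G$ such that $G_t\subseteq R_t$ for every $t$, and
$$\mathrm{opt}(G)\le \mathrm{tow}_{O(j+1)}(kd)\cdot\mathrm{opt}(R).$$

**Theorem 6 (chasing unions of flats).** For every norm on $\mathbb R^d$, there is a $\mathrm{tow}_{O(j+1)}(kd)$-competitive algorithm for $(k,j)$-instances.

**Corollary 7.**

1. *(Several servers)* Chasing flats in $\mathbb R^d$ with $k$ servers has competitive ratio at most $\mathrm{tow}_{O(kd)}(kd)$.
2. *(Any dimension)* In Euclidean space of any dimension, $(k,j)$-instances have competitive ratio at most $\mathrm{tow}_{O(j+1)}(k)$.
3. *(Cost functions)* Suppose that at time $t$ the algorithm sees a function
$$f_t(x)=\min_{i\in[k]}\|A_{t,i}x-b_{t,i}\|_2$$
on $\mathbb R^d$, moves to $x_t$, and pays its movement plus $f_t(x_t)$. The matrices and vectors are arbitrary. This problem has competitive ratio at most $\mathrm{tow}_{O(d)}(kd)$.

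**Theorem 8 (dichotomy).** Let $\mathcal K$ be a family of nonempty closed convex subsets of $\mathbb R^d$ that is invariant under all maps $x\mapsto\lambda x+b$ with $\lambda\ne0$. Unions of two members of $\mathcal K$ admit a deterministic competitive algorithm if and only if every member of $\mathcal K$ is a flat.

# 3 Algorithms

Every procedure below reads and writes sequences. At time $t$, it computes the $t$th entry of each sequence in the order listed, so it is online.

**Overview of Algorithm 1.** The input is any instance. The output is a slowly moving ball such that one cheap solution stays inside it and another stays well outside it. Its radius measures how spread out the nearly optimal positions are, and may be zero. Its center moves only when it is no longer nearly optimal. Comparing work function values with a discounted distance, as in Line 3, is a device from the generalized work function algorithm [7, 18].

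> **Algorithm 1: Ball$(R)$**
>
> **Output:** A path $a$ and radii $r_t\ge0$ that satisfy Lemma 9.
>
> 1. Set $a_0:=o$ and $\mu_0:=s_0:=r_0:=0$. For $t=1,2,\ldots$, run Lines 2–5.
> 2. $\mu_t:=\min_p w_t(p)$.
> 3. $s_t:=\max_{p,p'}\big[\tfrac14\|p-p'\|-(w_t(p)-\mu_t)-(w_t(p')-\mu_t)\big]$.
> 4. If $w_t(a_{t-1})\le\mu_t+s_t/16$, set $a_t:=a_{t-1}$. Otherwise let $a_t$ be a minimizer of $w_t$.
> 5. Output $a_t$ and $r_t:=s_t/4$.

**Overview of Algorithm 2.** We restrict the requests to the ball and repeat, $m$ times in total. Each round leaves one cheap solution outside. The center of the last ball is the anchor.

> **Algorithm 2: Anchor$(R,m)$**
>
> **Output:** A path that satisfies Lemma 11.
>
> 1. $R^0:=R$.
> 2. For $i=1,\ldots,m$, set $(a^i,r^i):=$ Ball$(R^{i-1})$ and $R^i_t:=R^{i-1}_t\cap B(a^i_t,r^i_t)$.
> 3. Output $a^m$.

**Overview of Algorithm 3.** We cut the flats at an anchor until only points remain. The number of rounds for each anchor is defined by $q(k,-1)=1$ and, for $j\ge0$,
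$$m(k,j)=k^{\,q(kd,\,j-1)}+1,\qquad q(k,j)=2^{\,m(k,j)+1}\,q(kd,j-1).\tag{2}$$

> **Algorithm 3: Online-Centroid-Set$(R,k,j)$**
>
> **Output:** An instance that satisfies Theorem 5.
>
> 1. If $j=0$, output $R$ and stop.
> 2. $a:=$ Anchor$(R,m(k,j))$.
> 3. Output Online-Centroid-Set$(\mathrm{cut}(R,a),kd,j-1)$.

**Overview of Algorithm 4.** Once the requests are finite sets, an anchor computed with enough rounds serves them itself.

> **Algorithm 4: Chase$(R,k,j)$**
>
> **Output:** A path that serves $R$.
>
> 1. $G:=$ Online-Centroid-Set$(R,k,j)$.
> 2. Output Anchor$(G,kd^j+1)$.

# 4 Analysis

Fix the horizon $T$. Only the outputs of the algorithms have to be online. The other paths constructed in this section may depend on the whole instance. Put $\gamma=320^{d+2}$.

## 4.1 Algorithm 1: Ball

**Lemma 9.** Let $R$ be an instance and $(a,r)=$ Ball$(R)$. There are paths $x$ and $y$ that serve $R$ and satisfy
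$$\|y_t-a_t\|\le r_t\quad\text{and}\quad\|x_t-a_t\|\ge2r_t\qquad\text{for all }t.$$
Each of $a,x,y$ has length at most $\gamma\cdot\mathrm{opt}(R)$.

*Proof.* The extrema in Lines 2 and 3 are attained since $w_t(p)\ge\|p-o\|$. Taking $p=p'$ to be a minimizer of $w_t$ shows that $s_t\ge0$. Let
$$\varphi_t=2\mu_t-s_t=\min_{p,p'}\big[w_t(p)+w_t(p')-\tfrac14\|p-p'\|\big],\qquad u_t=2\mu_t+\varphi_t.$$
Both $\mu_t$ and $\varphi_t$ start at $0$ and are non-decreasing, and $\mu_T=\mathrm{opt}(R)$. Hence $s_t\le2\mu_t\le u_t\le4\,\mathrm{opt}(R)$. For $b\le t$ we also have
$$|s_t-s_b|\le u_t-u_b,\qquad \mu_t-\mu_b\le\tfrac12(u_t-u_b).\tag{3}$$
Line 4 guarantees
$$w_t(a_t)\le\mu_t+s_t/16.\tag{4}$$

**Length of $a$.** Suppose that $a$ moves at time $t$. Then $w_{t-1}(a_t)\le w_t(a_t)=\mu_t$. Use the pair $a_{t-1},a_t$ in the definition of $s_{t-1}$. With (3) and (4), this gives
$$\|a_t-a_{t-1}\|\le4\Big(s_{t-1}+\frac{s_{t-1}}{16}+\mu_t-\mu_{t-1}\Big)\le5s_{t-1}+2(u_t-u_{t-1}).\tag{5}$$

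Partition the times greedily into blocks. A block that starts at $b$ has *scale* $\sigma=s_b$ and contains all $t\ge b$ with $u_t-u_b\le\sigma/64$. From the start of a block to the start of the next, $u$ grows by more than $\sigma/64$. The last block has scale at most $u_T$. So the scales sum to at most $65u_T\le260\,\mathrm{opt}(R)$. Within a block, (3) gives
$$|s_t-\sigma|\le\sigma/64,\qquad\mu_t\le\mu_b+\sigma/128.$$

Consider a block with $\sigma>0$, and let $t<t'$ be two times in it at which $a$ moves. The point $a_t$ was abandoned at some time in $(t,t']$, so $w_{t'}(a_t)>\mu_b+\sigma/32$. On the other hand, $w_{t'}(a_{t'})\le\mu_b+\sigma/128$. Since $w_{t'}$ is $1$-Lipschitz,
$$\|a_t-a_{t'}\|>\sigma/64.$$
Both points have $w_b$-value at most $\mu_b+\sigma/128$, so the definition of $s_b$ gives
$$\|a_t-a_{t'}\|\le5\sigma.$$
A cube of side $5\sigma$ is covered by $320^d$ cubes of side $\sigma/64$. Thus $a$ moves at most $320^d$ times in the block.

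Charge the term $5s_{t-1}$ of (5) to the block that contains $t-1$. A block of scale $\sigma$ receives at most $6\sigma(320^d+1)$, and this also holds when $\sigma=0$. Therefore
$$\mathrm{len}(a)\le\big(1560(320^d+1)+8\big)\mathrm{opt}(R)\le1600\cdot320^d\,\mathrm{opt}(R).\tag{6}$$

**Fallback points.** We treat both paths at once. Let $\eta=1$ for $y$ and $\eta=-1$ for $x$. Call a point *acceptable* at time $t$ if it satisfies the inequality that the lemma requires of the path. Define
$$P_t(z)=w_t(z)+\tfrac\eta2\|z-a_t\|.$$
We claim that there is an acceptable $p_t\in R_t$ with $P_t(p_t)\le2\mu_t$ and
$$P_t(z)-P_t(p_t)\ge\tfrac1{10}\|z-p_t\|\quad\text{for every unacceptable }z.\tag{7}$$

For $\eta=1$, obtain $p_t$ by applying (1) to $a_t$. By (4),
$$\|p_t-a_t\|\le s_t/16\le r_t,\qquad P_t(p_t)\le\mu_t+s_t/16\le2\mu_t.$$
An unacceptable $z$ has $\ell:=\|z-a_t\|>s_t/4$. Hence $P_t(z)-P_t(p_t)\ge\ell/2-\ell/4$ and $\|z-p_t\|\le5\ell/4$. This proves (7).

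For $\eta=-1$, take a pair that attains $s_t$. By the triangle inequality through $a_t$, one of its points $p$ satisfies
$$\tfrac14\|p-a_t\|-(w_t(p)-\mu_t)\ge s_t/2.$$
Replacing $p$ by the point $p_t\in R_t$ given by (1) preserves this inequality. Hence
$$\ell:=\|p_t-a_t\|\ge2s_t\ge2r_t,\qquad P_t(p_t)\le\mu_t-\ell/4.$$
An unacceptable $z$ has $\|z-a_t\|<s_t/2\le\ell/4$. So $P_t(z)\ge\mu_t-\ell/8$ and $\|z-p_t\|\le5\ell/4$, which again proves (7).

**The two paths.** We build a path $v$ backwards, starting from $v_T=p_T$. Given $v_{t+1}$, let $z\in R_t$ be the point that (1) gives for $v_{t+1}$ at time $t$. Since $w_t\le w_{t+1}$,
$$P_t(z)\le P_{t+1}(v_{t+1})-\tfrac12\|v_{t+1}-z\|+\tfrac12\|a_{t+1}-a_t\|.$$
Set $v_t=z$ if $z$ is acceptable, and $v_t=p_t$ otherwise. By (7), in both cases
$$\tfrac1{10}\|v_{t+1}-v_t\|\le P_{t+1}(v_{t+1})-P_t(v_t)+\tfrac12\|a_{t+1}-a_t\|.$$
The path $v$ serves $R$ and is always acceptable. Since $v_0=a_0=o$, we have $P_0(v_0)=0$. Summing over $t$ and using (6) yields
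$$\mathrm{len}(v)\le20\,\mathrm{opt}(R)+5\,\mathrm{len}(a)\le\gamma\cdot\mathrm{opt}(R).\qquad\square$$

## 4.2 Algorithm 2: Anchor

The next definition says that two paths can be close to each other only when they are close to the anchor.

**Definition 10 (fan).** Let $K\ge1$. Paths $x^1,\ldots,x^m$ form a *$K$-fan around* a path $a$ if
$$\|x^{i'}_t-a_t\|\le K\,\|x^i_t-x^{i'}_t\|\qquad\text{for all }t\text{ and all }i<i'.$$
The *length* of the fan is the largest length among $a,x^1,\ldots,x^m$.

**Lemma 11.** Let $R$ be an instance and $a=$ Anchor$(R,m)$. There is a $4$-fan around $a$, of length at most $\gamma^m\mathrm{opt}(R)$, that consists of $m$ paths serving $R$.

*Proof.* Apply Lemma 9 to $R^{i-1}$ for $i=1,\ldots,m$. Its inner path serves $R^i$. So $R^i$ is an instance, and $\mathrm{opt}(R^i)\le\gamma^i\mathrm{opt}(R)$ by induction. Let $x^i$ be the outer path. It serves $R^{i-1}$, and hence $R$. The lengths of $x^1,\ldots,x^m$ and $a=a^m$ are at most $\gamma^m\mathrm{opt}(R)$.

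Fix $t$ and $i<i'$, and pick any $p\in R^m_t$. The points $x^{i'}_t$, $x^m_t$ and $p$ all lie in $B(a^i_t,r^i_t)$, whereas $\|x^i_t-a^i_t\|\ge2r^i_t$. Thus $\|x^i_t-x^{i'}_t\|\ge r^i_t$. Similarly, $p\in B(a^m_t,r^m_t)$ gives $r^m_t\le\|x^m_t-p\|\le2r^i_t$. Therefore
$$\|x^{i'}_t-a^m_t\|\le\|x^{i'}_t-p\|+r^m_t\le4r^i_t\le4\|x^i_t-x^{i'}_t\|.\qquad\square$$

## 4.3 Algorithm 3: Online-Centroid-Set

### 4.3.1 Sliding Along a Line

**Lemma 12 (sliding).** Let $x,y$ be a $K$-fan around $a$, of length at most $L$. There is a path $z$ of length at most $81KL$ such that $z_t\in\mathrm{cut}(F,a_t)$ for every $t$ and every flat $F$ that contains $x_t$ and $y_t$.

*Proof.* Let $v_t=x_t-y_t$, so that $\|y_t-a_t\|\le K\|v_t\|$. We maintain a coordinate $e_t$ with
$$|v_t(e_t)|\ge\tfrac12\|v_t\|.\tag{8}$$
At time $0$, and whenever the previous coordinate violates (8), choose a coordinate of largest absolute value in $v_t$. Otherwise keep the previous coordinate. Define
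$$z_t=y_t+\theta_tv_t,\qquad\theta_t=\frac{a_t(e_t)-y_t(e_t)}{v_t(e_t)},$$
with $\theta_t=0$ if $v_t=0$. By (8), $|\theta_t|\le2K$.

Let $F$ contain $x_t$ and $y_t$. If $v_t=0$, then $z_t=y_t=a_t\in F$. Otherwise $z_t\in F$, the coordinate $e_t$ is not constant on $F$, and $z_t(e_t)=a_t(e_t)$. In both cases $z_t\in\mathrm{cut}(F,a_t)$.

To bound the length, write $\Delta p=\|p_t-p_{t-1}\|$ for any path $p$. Suppose first that $e_t=e_{t-1}=e$ and that $v_{t-1},v_t\ne0$. Let $z'=y_t+\theta_{t-1}v_t$. Then $\|z'-z_{t-1}\|\le\Delta y+2K\Delta v$. The vector $z_t-z'$ is a multiple of $v_t$, and $z_{t-1}(e)=a_{t-1}(e)$. So (8) gives
$$\|z_t-z'\|\le2|a_t(e)-z'(e)|\le2\Delta a+2\|z'-z_{t-1}\|.$$
Hence
$$\Delta z\le2\Delta a+3\Delta y+6K\Delta v.\tag{9}$$

In the remaining steps we use $\Delta z\le\Delta y+2K(\|v_{t-1}\|+\|v_t\|)$. If one of the two vectors vanishes, this implies (9).

Otherwise the coordinate changes at time $t$. Let $b<t$ be the last time at which the old coordinate $e$ was chosen, and let $\ell$ be the length of $v$ between times $b$ and $t$. The $2$-Lipschitz function $p\mapsto\|p\|-|p(e)|$ vanishes at $v_b$ and exceeds $\|v_t\|/2$ at $v_t$. So $\|v_t\|\le4\ell$ and $\|v_{t-1}\|\le5\ell$, and the step costs at most $\Delta y+18K\ell$.

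The intervals $(b,t]$ of different changes are disjoint. Since $\mathrm{len}(v)\le2L$,
$$\mathrm{len}(z)\le2\,\mathrm{len}(a)+3\,\mathrm{len}(y)+24K\,\mathrm{len}(v)\le81KL.\qquad\square$$

**Corollary 13.** Let $R$ be a $(k,j)$-instance, $q\ge1$ and $m=k^q+1$. Let $x^1,\ldots,x^m$ be a $K$-fan around $a$, of length at most $L$. Call a time *covered* if all the $x^i$ serve it.

1. If $j=0$, then $a$ serves every covered time.
2. If $j\ge1$, there is a family of at most $m^2$ paths, each of length at most $81KL$, such that any set of at most $q$ covered times is served in $\mathrm{cut}(R,a)$ by a single member.

*Proof.* For part 1, two of the points $x^i_t$ coincide, since $R_t$ has at most $k$ points. By Definition 10 they equal $a_t$.

For part 2, apply Lemma 12 to every pair $x^i,x^{i'}$ with $i<i'$. Given at most $q$ covered times, label each $x^i$ by a choice of one requested flat that contains it at each of these times. There are at most $k^q$ labels, so two paths have the same label. The path built from this pair serves all these times in $\mathrm{cut}(R,a)$. $\square$

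### 4.3.2 A Helly-Type Theorem for Paths

Call a family of paths *$q$-good* for an instance if every set of at most $q$ times is served by a single member. We show that for large enough $q$, such a family can be merged into one solution. The first step turns the family into fans around a common path.

**Lemma 14.** Let $m\ge2$ and $q\ge1$. Let $x^1,\ldots,x^n$ be a $(2^{m+1}q)$-good family for an instance $R$, consisting of paths of length at most $L$, none of which serves $R$. Then $m\le n$, and there are a path $a$ and at most $2^n$ fans around $a$ such that:

1. Each is a $2n$-fan of $m$ paths and has length at most $3n^4L$.
2. For every set of at most $q$ times, there is a fan all of whose paths serve all these times.

*Proof.* For $A\subseteq[n]$, let $\nu(A)$ be the least size of a set of times such that every $x^i$ with $i\in A$ fails to serve at least one of them. The function $\nu$ is subadditive, equals $1$ on singletons, and satisfies $\nu([n])>2^{m+1}q$.

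For each set of at most $q$ times, consider the set $S$ of indices of the paths that serve all these times. Let $\mathcal S$ be the collection of these sets. Then $|\mathcal S|\le2^n$, and
$$\nu(A)\le q\quad\text{whenever }A\text{ is disjoint from some }S\in\mathcal S.\tag{10}$$

**Selecting indices from an order.** Let $e_1,\ldots,e_Q$ be any order of the $Q=\binom n2$ pairs in $[n]$. Let $\Gamma_h$ be the graph on $[n]$ with edges $e_{h+1},\ldots,e_Q$.

We choose a connected component $C_h$ of each $\Gamma_h$, starting with $C_0=[n]$. Deleting $e_h$ splits $C_{h-1}$ into at most two components. Let $C_h$ be the one with larger $\nu$, breaking ties by the smallest index. Then $\nu(C_{h-1})\le2\nu(C_h)$, and $C_Q$ consists of a single index $\alpha$. Call $C_{h-1}\setminus C_h$ the *$h$th layer*. The sets $C_0,\ldots,C_h$ depend only on $e_1,\ldots,e_h$.

Every $S\in\mathcal S$ meets at least $m$ layers. Indeed, suppose that it meets only the layers $h_1<\cdots<h_r$ with $r<m$, and put $h_0=0$. The sets $C_{h_r}\setminus C_Q$ and $C_{h_{i-1}}\setminus C_{h_i-1}$ avoid $S$. By (10),
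$$\nu(C_{h_r})\le q+1,\qquad\nu(C_{h_{i-1}})\le q+2\nu(C_{h_i}).$$
Hence $\nu([n])+q\le2^r(2q+1)<2^{m+1}q$, a contradiction. In particular, $m\le n$.

For $i\in[m]$, let $\alpha(S,i)$ be the smallest element of $S$ in the $i$th layer that meets $S$. We call $\alpha$ and the $\alpha(S,i)$ the *selected indices*.

**Maintaining the order.** For a pair $e=\{i,i'\}$ let $\delta_t(e)=\|x^i_t-x^{i'}_t\|$. For the current order and time, let $M_p=\max_{h\ge p}\delta_t(e_h)$. We maintain
$$\delta_t(e_p)\ge M_p/2\qquad\text{for all }p.\tag{11}$$
At time $0$, sort the pairs by decreasing $\delta_0$. If (11) fails at a later time $t$, take the least violating position $p$ and sort the positions $p,\ldots,Q$ by decreasing $\delta_t$. This leaves $M_1,\ldots,M_p$ unchanged and restores (11). Let $\beta_t=M_p$ in this case, and $\beta_t=0$ if no sorting is needed.

Let $\Delta_t=\sum_i\|x^i_t-x^i_{t-1}\|$, so that $\sum_t\Delta_t\le nL$. The potential $\sum_p(M_p-\delta_t(e_p))$ is nonnegative and starts at $0$. The movement at time $t$ raises it by at most $2Q\Delta_t\le n^2\Delta_t$. Sorting preserves the terms before position $p$ and makes the others zero, so it lowers the potential by at least $\beta_t/2$. Therefore
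$$\sum_t\beta_t\le2n^3L.\tag{12}$$

**The fans.** Using the indices selected by the order at time $t$, define
$$a_t=x_t^{\alpha},\qquad y^{S,i}_t=x_t^{\alpha(S,i)}.$$
Since $\alpha(S,i)\in S$ at all times, the paths $y^{S,1},\ldots,y^{S,m}$ serve every set of times that gives rise to $S$. This is property 2.

Fix $t$ and $i<i'$, and suppose that $\alpha(S,i)$ lies in layer $h$. Both $\alpha(S,i')$ and $\alpha$ lie in the component $C_h$ of $\Gamma_h$, while $\alpha(S,i)$ does not. So the pair $\{\alpha(S,i),\alpha(S,i')\}$ is $e_g$ for some $g\le h$. By (11), every edge $e$ of $\Gamma_h$ has $\delta_t(e)\le2\delta_t(e_g)$. Fewer than $n$ such edges connect $\alpha(S,i')$ to $\alpha$. Hence
$$\|y^{S,i'}_t-a_t\|\le2n\,\|y^{S,i}_t-y^{S,i'}_t\|.$$

It remains to bound the lengths. Sorting from position $p$ preserves $C_0,\ldots,C_{p-1}$. A selected index that lies in one of the first $p-1$ layers, either before or after the sorting, is therefore unchanged. Every other selected index lies in $C_{p-1}$ both before and after. This set is connected by pairs at distance at most $\beta_t$, so the selected point jumps by at most $n\beta_t$. By (12), each constructed path has length at most
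$$\sum_t(\Delta_t+n\beta_t)\le3n^4L.\qquad\square$$

Define the increasing functions
$$H_0(n)=3n^4,\qquad H_j(n)=486\,n^5\,H_{j-1}(n^22^n).$$

**Theorem 15 (Helly-type theorem for paths).** Let $R$ be a $(k,j)$-instance. If a family of at most $n$ paths, each of length at most $L$, is $q(k,j)$-good for $R$, then $\mathrm{opt}(R)\le H_j(n)\,L$.

*Proof.* We use induction on $j$, for all $k$ simultaneously. We may assume that the family has exactly $n$ members and that none of them serves $R$. By (2), Lemma 14 applies with $q=q(kd,j-1)$ and $m=m(k,j)=k^q+1$. Let $a$ be the path that it provides.

If $j=0$, every time is covered by some fan. By Corollary 13(1), $a$ serves $R$, and its length is at most $3n^4L$.

If $j\ge1$, apply Corollary 13(2) to every fan. This gives at most $n^22^n$ paths, each of length at most
$$81\cdot2n\cdot3n^4L=486n^5L.$$
All the fans are around the same path $a$. So these paths form a $q(kd,j-1)$-good family for the single $(kd,j-1)$-instance $\mathrm{cut}(R,a)$. By induction, that instance is served by a path of length at most $H_j(n)L$. This path also serves $R$. $\square$

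### 4.3.3 Analysis of Algorithm 3

*Proof of Theorem 5.* There is nothing to prove for $j=0$. Let $j\ge1$, $m=m(k,j)$ and $a=$ Anchor$(R,m)$.

Lemma 11 gives a $4$-fan of $m$ paths around $a$ that covers every time. By Corollary 13(2), the instance $\mathrm{cut}(R,a)$ has a $q(kd,j-1)$-good family of at most $m^2$ paths, each of length at most $324\gamma^m\mathrm{opt}(R)$. Theorem 15 yields
$$\mathrm{opt}(\mathrm{cut}(R,a))\le324\,\gamma^m\,H_{j-1}(m^2)\cdot\mathrm{opt}(R).\tag{13}$$
After $j$ cuts we have a $(kd^j,0)$-instance $G$ with $G_t\subseteq R_t$. Its optimum exceeds $\mathrm{opt}(R)$ by at most a product of $j$ factors of the form (13).

Since $j\le d$, every first argument that occurs in (2) is at most $kd^{j+1}\le\mathrm{tow}_{O(1)}(kd)$. Each level of the recursions for $q$, $m$ and $H$ adds a bounded number of exponentiations. So each factor, and also their product, is at most $\mathrm{tow}_{O(j+1)}(kd)$. $\square$

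## 4.4 Algorithm 4: Chase

*Proof of Theorem 6.* First consider the maximum norm. Let $a$ be the output of Algorithm 4. By Lemma 11, there is a fan around $a$ of $kd^j+1$ paths that serve $G$, and
$$\mathrm{len}(a)\le\gamma^{kd^j+1}\mathrm{opt}(G).$$
By Corollary 13(1) with $q=1$, the path $a$ serves $G$, and hence $R$. Theorem 5 now gives the stated ratio.

For any other norm $N$ on $\mathbb R^d$, Auerbach's lemma gives a basis in whose coordinates $\|x\|\le N(x)\le d\|x\|$. A change of basis preserves flats and their dimensions. Running the algorithm in these coordinates loses a further factor of at most $d$. $\square$

## 4.5 Several Servers, Cost Functions and Other Shapes

*Proof of Corollary 7.*

**Part 1.** Write a placement as $(x^1,\ldots,x^k)\in\mathbb R^{kd}$, with the sum of the $k$ norms as its norm. A requested flat $F$ is served exactly on the union of the $k$ flats $\{x^i\in F\}$. Apply Theorem 6 in dimension $kd$.

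**Part 2.** We use the re-embedding idea of [2, 4]. The affine hull of $R_{t-1}\cup R_t$ has dimension less than $d'=2k(j+1)$. Suppose that we have an isometric embedding of the affine hull of $R_{t-1}$ into Euclidean $\mathbb R^{d'}$. Extend it to the affine hull of $R_{t-1}\cup R_t$, and then restrict it to the affine hull of $R_t$.

This constructs online a $(k,j)$-instance in $\mathbb R^{d'}$ and preserves all distances between consecutive requests. The serving paths of the two instances therefore correspond and have equal lengths. Apply Theorem 6 in dimension $d'$.

**Part 3.** We adapt the reduction from functions to sets in [5]. The columns of $A_{t,i}$ and the vector $b_{t,i}$ span a space of dimension at most $d+1$, so we may assume that they have $d+1$ rows. Work in $\mathbb R^d\times\mathbb R^{d+1}$, with the sum of the movement norm and the Euclidean norm, starting at $(o,0)$. Replace $f_t$ by two requests: first
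$$\bigcup_{i\in[k]}\{(x,\,A_{t,i}x-b_{t,i})\mid x\in\mathbb R^d\},$$
and then $\mathbb R^d\times\{0\}$. This is a $(k,d)$-instance whose optimum is at most twice the original optimum.

Run the algorithm of Theorem 6, and let $x_t$ be the first component of its answer to the first request. During that move, the second component goes from $0$ to a vector of norm at least $f_t(x_t)$. Hence the simulated movement pays for both the movement and the function values. $\square$

In part 3, take $x=(x^1,\ldots,x^k)$ to be a tuple of centers. The functions $c_t\min_i\mathrm{dist}(x^i,F_t)$, for weights $c_t\ge0$ and flats $F_t$, give online $k$-median of flats. The functions $\min_i|\langle g_t,x^i\rangle-b_t|$ give mixed linear regression.

*Proof of Theorem 8.* If all members are flats, apply Theorem 6. The converse is the standard obstruction for two intervals (compare [6]), placed inside an arbitrary convex set.

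Let $C\in\mathcal K$ not be a flat, and assume that the starting point is the origin. Choose $p$ on the relative boundary of $C$ and $p+v$ in its relative interior. There is a linear functional $f$ with $f\ge f(p)$ on $C$ and $f(v)=1$.

Fix $\varepsilon\in(0,1)$. When the algorithm is at a point $x$, let $c=f(x)$ and request the union of
$$(c+\varepsilon)v+(|c|+1)(C-p)\qquad\text{and}\qquad(c-\varepsilon)v-(|c|+1)(C-p).$$
Both sets belong to $\mathcal K$, and $|f-c|\ge\varepsilon$ on their union. So in $T$ steps the algorithm pays at least $\varepsilon T/\|f\|_*$, where $\|f\|_*$ is the dual norm.

The request contains $(c\pm\varepsilon)v$, as well as every $\theta v$ with $\theta\in[0,1]$ and $|\theta-c|\ge\varepsilon$. Choose $\theta\in[0,1]$ uniformly at random and stay at $\theta v$, with a detour to the nearer of $(c\pm\varepsilon)v$ whenever $|\theta-c|<\varepsilon$. At each step, a detour has probability at most $2\varepsilon$ and costs at most $2\varepsilon\|v\|$. Thus the optimum is at most $(1+4\varepsilon^2T)\|v\|$.

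Letting $T\to\infty$ and then $\varepsilon\to0$ rules out every finite ratio, even if an additive constant is allowed. $\square$

# 5 Conclusions and Future Work

Any fixed number of servers can chase lines and flats competitively, and flats are the only convex shapes whose unions can be chased deterministically. The proof lowers the dimension of the requests one step at a time, until a finite centroid set remains.

Our ratios are very large, and we do not claim that they are optimal. Some exponential growth is unavoidable: the lower bound of $2^k-1$ in [15] applies to unions of $k$ axis-parallel hyperplanes in $\ell_1^k$. We leave three questions open:

- Can $k$ servers chase lines with a ratio independent of $d$? Corollary 7(2) gives this only for one server and unions of lines.
- What is the best ratio for two servers and lines in the plane?
- Is there a competitive algorithm that runs in polynomial time for fixed $k$ and $d$?

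# Bibliography

[1] A. Antoniadis, N. Barcelo, M. Nugent, K. Pruhs, K. Schewior, M. Scquizzato. Chasing convex bodies and functions. LATIN 2016.

[2] C. J. Argue, A. Gupta, G. Guruganesh. Dimension-free bounds for chasing convex functions. COLT 2020.

[3] C. J. Argue, A. Gupta, G. Guruganesh, Z. Tang. Chasing convex bodies with linear competitive ratio. SODA 2020.

[4] M. Bienkowski, J. Byrka, M. Chrobak, C. Coester, Ł. Jeż, E. Koutsoupias. Better bounds for online line chasing. arXiv:1811.09233.

[5] S. Bubeck, Y. T. Lee, Y. Li, M. Sellke. Competitively chasing convex bodies. STOC 2019.

[6] S. Bubeck, Y. Rabani, M. Sellke. Online multiserver convex chasing and optimization. SODA 2021. arXiv:2004.07346.

[7] W. R. Burley. Traversing layered graphs using the work function algorithm. J. Algorithms 20, 1996.

[8] C. Coester, Y. Huang, M. Mitzenmacher. Competitive online clustering with movement cost. arXiv:2610.22824.

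[9] C. Coester, E. Koutsoupias, M. Zbysiński. The $k$-server conjecture is true. arXiv:2609.15979.

[10] C. Coester, A. Tudose. Chasing small sets optimally against adaptive adversaries. arXiv:2605.10927.

[11] M. Deza, P. Frankl. A Helly type theorem for hypersurfaces. J. Combin. Theory Ser. A 45, 1987.

[12] J. Friedman, N. Linial. On convex body chasing. Discrete Comput. Geom. 9, 1993.

[13] A. Fiat, D. Foster, H. Karloff, Y. Rabani, Y. Ravid, S. Vishwanathan. Competitive algorithms for layered graph traversal. SIAM J. Comput. 28, 1998.

[14] E. Koutsoupias, C. H. Papadimitriou. On the $k$-server conjecture. J. ACM 42, 1995.

[15] E. Koutsoupias, D. S. Taylor. The CNN problem and other $k$-server variants. Theoret. Comput. Sci. 324, 2004.

[16] Y. Marom, D. Feldman. $k$-Means clustering of lines for big data. NeurIPS 2019. Extended in Y. Marom, *$k$-Clustering of Lines and Its Applications*, M.Sc. thesis, arXiv:1903.06904.

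[17] M. Sellke. Chasing convex bodies optimally. SODA 2020.

[18] R. Sitters. The generalized work function algorithm is competitive for the generalized 2-server problem. SIAM J. Comput. 43, 2014.

[19] R. Sitters, L. Stougie. The generalized two-server problem. J. ACM 53, 2006.
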